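\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Imid}{I^{\mathrm{mid}}}
\newcommand{\seteq}{\coloneqq}

\title{On passive scalars at the Obukhov--Corrsin exponent}
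\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a passive scalar carried by an incompressible flow of H\"older regularity $\alpha$. Obukhov and Corrsin predicted that its mean square increments at distance $\ell$ have order $\ell^{1-\alpha}$, down to the scale where molecular diffusion takes over. For every $\alpha\in(0,1)$ and every dimension $d\geq 2$, we construct a time-periodic $C^\alpha$ velocity field for which this law holds up to constant factors, with no loss in the exponent and no logarithmic correction. The constants do not depend on the diffusivity, the datum, or the starting time.

The same field dissipates anomalously in every time interval, obeys Richardson's law of pair dispersion, and produces the Obukhov--Corrsin spectrum under steady random forcing. It is built from iterated column tilings of space-time, resembling those that Ebrahimnejad and Lee used to construct transient planar graphs of uniform polynomial growth.
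\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Say that $\theta$ is a \emph{passive scalar} with velocity $v$ and diffusivity $\kappa\in(0,1]$ if
\begin{equation}\label{eq:ad}
\partial_t\theta+v\cdot\nabla\theta=\kappa\Delta\theta
\end{equation}
on the torus $\T^d=\R^d/\Z^d$, where $v$ is divergence-free. Write $\theta_t=\theta(t,\cdot)$, and let $\|\cdot\|$ be the norm of $L^2(\T^d)$. The \emph{structure function} of $f$ at scale $\ell$, and the variance \emph{dissipated} between times $s$ and $t$, are
\[
S(f,\ell)\seteq\frac1{(2\ell)^d}\int_{[-\ell,\ell]^d}\|f(\cdot+h)-f\|^2\,dh,
\qquad
\cE[s,t]\seteq\|\theta_s\|^2-\|\theta_t\|^2 .
\]

If $v$ is $\alpha$-H\"older, an eddy of size $\ell$ turns over in time $\ell^{1-\alpha}$. This is faster than molecular diffusion as long as $\ell$ exceeds
\[
\ell_\kappa\seteq\kappa^{1/(1+\alpha)}.
\]
Obukhov \cite{Obu49} and Corrsin \cite{Cor51} argued that in a turbulent flow, variance spends about one turnover time at each scale before passing to the next. If it is supplied at rate $\chi$, one should therefore see $S(\theta,\ell)\approx\chi\,\ell^{1-\alpha}$ for $\ell\geq\ell_\kappa$. They considered $\alpha=1/3$, where this is the $5/3$ law for the scalar spectrum.

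One direction is well understood. By the commutator estimate of Constantin, E, and Titi \cite{CET94}, scalars that are uniformly more regular than the exponent $(1-\alpha)/2$ lose no variance in the limit $\kappa\to0$; see \cite{Eyi96,DEIJ22}. The open problem is to find a velocity field that attains this bound. The difficulty lies in the quantifiers. A self-similar mixer, such as those of \cite{Dep03,ACM19}, can push one prepared datum through the scales at the right speed. But the law describes a steady state, so the flow must do this for whatever is injected, whenever it is injected.

There has been much progress below the critical exponent. Drivas, Elgindi, Iyer, and Jeong \cite{DEIJ22} gave deterministic examples of \emph{anomalous dissipation}, meaning a loss of variance that persists as $\kappa\to0$. Colombo, Crippa, and Sorella \cite{CCS23} combined it with uniform regularity of any order $\beta<(1-\alpha)/2$ for a particular datum, and Elgindi and Liss \cite{ElL24} obtained anomalous dissipation for all smooth data. In these examples the dissipation occurs at a single time. For $\alpha<1/3$, Armstrong and Vicol \cite{AV25} used iterated homogenization to produce dissipation that is spread out in time, along a sequence of diffusivities. In that setting, Burczak, Sz\'ekelyhidi, and Wu \cite{BSW26} proved uniform $C^\beta$ bounds for $\beta<(1-\alpha)/2$. Hess-Childs and Rowan \cite{HR25a,HR25b} treated every $\alpha\in(0,1)$ and every datum. They also proved Richardson dispersion, and a uniform gain of regularity with a smaller exponent than the predicted one.

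Sharper results are available in Kraichnan-type models, where the velocity is a white noise in time and the exponents differ accordingly. See \cite{GGM24,DGP25} for sharp regularization, and Rowan \cite{Row25} for the spectrum up to logarithms. For velocities that are functions, we know of no earlier example in which all data attain the critical exponent. We construct one.

\begin{theorem}\label{thm:oc}
For every $d\geq2$ and $\alpha\in(0,1)$, there are constants $C,c>0$ and a divergence-free field $v\in C^\alpha(\R\times\T^d;\R^d)$, of period $2$ in time, with the following property. Let $\kappa\in(0,1]$ and $s\in\R$, and let $\theta$ solve \eqref{eq:ad} with $\theta_s=f$, where $f\in L^2(\T^d)$ has mean zero. Then
\begin{equation}\label{eq:oc-upper}
\int_s^\infty S(\theta_t,\ell)\,dt\leq C\,\ell^{1-\alpha}\|f\|^2,\qquad\forall\,\ell\in(0,1].
\end{equation}
If moreover $0\neq f\in H^1(\T^d)$ and $L_f\seteq c\,\|f\|/\|\nabla f\|$, then
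\begin{equation}\label{eq:oc-lower}
\int_s^\infty S(\theta_t,\ell)\,dt\geq c\,\ell^{1-\alpha}\|f\|^2,\qquad\forall\,\ell\in[\ell_\kappa,L_f].
\end{equation}
\end{theorem}

The lower bound holds for every $C^\alpha$ field, with constants depending on its norm, so the content of the theorem is \eqref{eq:oc-upper}. It says that arbitrary $L^2$ data gain $(1-\alpha)/2$ derivatives in the Besov sense, uniformly in $\kappa$. In particular, solutions are uniformly bounded in $L^2_tH^\beta_x$ for every $\beta<(1-\alpha)/2$.

In the remaining statements, $v$ is the field of Theorem~\ref{thm:oc}, and implicit constants depend only on $d$ and $\alpha$. Suppose that we add a source $f\,dB_t$ to the right side of \eqref{eq:ad}, where $B$ is a real Brownian motion and $f\neq0$ is a mean-zero function in $H^1$. Let $\Theta$ be the mean-zero solution that has been running since time $-\infty$, and let $E(\xi)\seteq\frac12\int_0^2\E|\hat\Theta_t(\xi)|^2\,dt$ be its spectrum.

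\begin{corollary}\label{cor:spectrum}
There is a number $\lambda=\lambda(d,\alpha)>1$ such that, for every such $f$ and every $\kappa\in(0,1]$,
\[
\sum_{N\leq|\xi|<\lambda N}E(\xi)\asymp N^{-(1-\alpha)}\|f\|^2,\qquad\forall\,N\in\left[\frac1{L_f},\frac1{\lambda\ell_\kappa}\right].
\]
\end{corollary}

Both results come from a law that is local in time. The structure function is controlled by the dissipation during the last turnover time, and it controls the dissipation during the next one.

\begin{theorem}\label{thm:local}
Let $\ell_\kappa\leq\ell\leq1$ and $\tau\seteq\ell^{1-\alpha}$. For every $t\in\R$, every solution of \eqref{eq:ad} on $[t-\tau,t+\tau]$ satisfies
\[
\cE[t,t+\tau]\lesssim S(\theta_t,\ell)\lesssim\cE[t-\tau,t].
\]
\end{theorem}

Our estimates are in mean square. We do not obtain the critical exponent in H\"older norms of $\theta$, so the $C^\beta$ bounds of \cite{BSW26} are not comparable with ours. We also make no claim that $v$ solves a fluid equation.

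\medskip\noindent
{\bf Dissipation and dispersion.}
Richardson \cite{Ric26} predicted that the squared distance between two particles grows like $r^3$ after time $r$. This is the case $\alpha=1/3$ of the next theorem.

\begin{theorem}\label{thm:richardson}
Let $s\in\R$ and $r,\kappa\in(0,1]$, and define $\sigma\seteq r^{2/(1-\alpha)}+\kappa r$.
\begin{enumerate}
\item Every mean-zero solution of \eqref{eq:ad} satisfies $\cE[s,s+r]\gtrsim\sigma\,\|\theta_s\|^2$.
\item Let $X$ and $X'$ solve $dX=v(t,X)\,dt+\sqrt{2\kappa}\,dW$ with independent noises, starting at time $s$ from the same uniformly random point. Then $\E\big[\dist(X_{s+r},X'_{s+r})^2\big]\asymp\sigma$.
\end{enumerate}
\end{theorem}

Thus anomalous dissipation takes place in every time interval, and without passing to a subsequence of diffusivities.

\medskip\noindent
{\bf Column tilings.}
The construction shares its iterated column structure with one from the theory of planar graphs. Ebrahimnejad and Lee \cite{EL21} cut a square into columns, subdivide the outer columns coarsely and the middle finely, and then substitute the pattern into each of its own tiles. (A version with cubes appears in \cite{EL21b}.) The coarse columns keep the geometry uniform at all scales, however fine the middle is made. The effective resistance obeys an affine recursion, and the parallel law makes that recursion a contraction.

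We use a similar pattern in space-time, where a column is a time interval. In the middle of each tile, the flow stirs at the scale of the tile. The outer columns hold tiles of the next level, and they dissipate the variance that the stirring has moved there. For the resistance of a tile we take the ratio of the variance across it to the energy dissipated in it. The outer columns act in parallel, and we obtain
\[
\rho_k\leq\tfrac12\rho_{k+1}+6
\]
for the resistance $\rho_k$ at level $k$. Since this is a contraction, no constant is lost from one scale to the next.

The fine middle is what gives the exact exponent. If small scales were idle during the stirring, they would wait much longer than their own turnover time, and \eqref{eq:oc-upper} would fail. If the next level were active, it would ruin the stirring. So we fill the middle with tiles that are $J$ levels finer still. A large fixed $J$ makes them harmless and changes only the constants.

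Two further ideas come from the fluid literature. Alternating cellular mixing with dissipation at the next scale is the mechanism of \cite{HR25a,HR25b}. Letting fine scales ride on the flow of the coarser ones, and controlling that flow by analyticity, follows \cite{AV25}. No homogenization is used here.

\subsection{Preliminaries}

Fix $d\geq2$ and $\alpha\in(0,1)$. We write $A\lesssim B$ if $A\leq CB$ with $C=C(d,\alpha)$, and $A\asymp B$ if both $A\lesssim B$ and $B\lesssim A$. The symbol $C_d$ denotes a constant depending only on $d$. For $z\in\C^d$ we put $|z|\seteq\max_a|z_a|$, and matrices carry the corresponding operator norm. For a set $A$, we use $|A|$ for its Lebesgue measure. As usual, $\|\nabla f\|^2=\sum_a\|\partial_af\|^2$.

Define $\omega(f,\ell)\seteq\inf\{\|f-g\|+\ell\|\nabla g\|:g\in C^\infty(\T^d)\}$. Plancherel's theorem gives
\begin{equation}\label{eq:equiv}
S(f,\ell)\asymp\sum_{\xi\in\Z^d}\min(1,\ell|\xi|)^2\,|\hat f(\xi)|^2\asymp\omega(f,\ell)^2 .
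\end{equation}
In particular, $S(f,\ell)\lesssim\ell^2\|\nabla f\|^2$, and $S(f,\ell)\asymp S(f,\ell')$ whenever $\ell\asymp\ell'$. If $f$ has mean zero and $\ell\leq1$, then $S(f,\ell)\gtrsim\ell^2\|f\|^2$.

For bounded divergence-free $v$, equation \eqref{eq:ad} has a unique solution in $C_tL^2\cap L^2_tH^1$ for each $L^2$ datum, and
\[
\cE[s,t]=2\kappa\int_s^t\|\nabla\theta_r\|^2\,dr .
\]
We write $\cE(I)$ for the dissipation during an interval $I$. The solution operator $P_{s,t}:\theta_s\mapsto\theta_t$ is a contraction on $L^2$. It preserves positivity, constants, and integrals. We will need two elementary lemmas about it.

\begin{lemma}\label{lem:compare}
Let $\phi$ be Lipschitz on $[s,t]\times\T^d$, and put $e_r\seteq P_{s,r}\phi_s-\phi_r$. Then for almost every $r$,
\[
\frac{d}{dr}\|e_r\|^2+\kappa\|\nabla e_r\|^2\leq\kappa\|\nabla\phi_r\|^2+2\int|e_r|\,|\partial_r\phi+v\cdot\nabla\phi|\,dx .
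\]
\end{lemma}

\begin{proof}
We have $\partial_re+v\cdot\nabla e-\kappa\Delta e=\kappa\Delta\phi-(\partial_r\phi+v\cdot\nabla\phi)$. Test this against $2e$, and use $2|\langle\nabla e,\nabla\phi\rangle|\leq\|\nabla e\|^2+\|\nabla\phi\|^2$.
\end{proof}

The second lemma is a form of the fluctuation--dissipation relation (cf.\ \cite{DE17}). It bounds the Dirichlet energy of a weighted bipartite graph whose two sides are partitions of the torus at two different times.

\begin{lemma}\label{lem:graph}
Let $\theta$ be a solution on $[s,t]$. Let $F=\sum_Ac_A\1_A$ and $G=\sum_Bc'_B\1_B$, where $\{A\}$ and $\{B\}$ are finite measurable partitions of $\T^d$. Define $\pi(A,B)\seteq\langle P_{s,t}\1_A,\1_B\rangle\geq0$. Then
\[
\sum_{A,B}\pi(A,B)\,(c_A-c'_B)^2\leq3\left(\cE[s,t]+\|\theta_s-F\|^2+\|\theta_t-G\|^2\right).
\]
\end{lemma}

\begin{proof}
The quadratic form $\mathcal B(f,g)\seteq\|f\|^2-2\langle P_{s,t}f,g\rangle+\|g\|^2$ is nonnegative, so $\sqrt{\mathcal B}$ is a seminorm on pairs. Since $\sum_B\pi(A,B)=|A|$ and $\sum_A\pi(A,B)=|B|$, the left side equals $\mathcal B(F,G)$. Now write
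\[
(F,G)=(\theta_s,\theta_t)+(F-\theta_s,0)+(0,G-\theta_t),
\]
and note that $\mathcal B(\theta_s,\theta_t)=\cE[s,t]$.
\end{proof}

\section{A velocity field of bounded resistance}\label{sec:construction}

We now build $v$, show that it is $\alpha$-H\"older (Lemma~\ref{lem:holder}), and bound the resistance of its tiles (Theorem~\ref{thm:resistance}).

\subsection{Tilings of space-time}

Set $M\seteq14$ and $b\seteq2M+2=30$. For $k\geq0$, let $\tau_k\seteq b^{-k}$, and let $\ell_k$ be the power of $2$ with
\[
\tfrac14\tau_k^{1/(1-\alpha)}<\ell_k\leq\tfrac12\tau_k^{1/(1-\alpha)}.
\]
The ratios $\ell_k/\ell_{k+1}$ are powers of $2$ between $15$ and $2b^{1/(1-\alpha)}$. Denote the largest of them by $\Lambda$. Let $\cQ_k$ be the standard partition of $\T^d$ into cubes of side $\ell_k$; these partitions are nested. Observe that
\begin{equation}\label{eq:speeds}
\frac{\ell_j}{\tau_j}\leq2\,b^{-(j-k)\alpha/(1-\alpha)}\,\frac{\ell_k}{\tau_k},\qquad j\geq k.
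\end{equation}

All of our stirring is done by rescaled copies of a single field. We need no quantitative bound on it.

\begin{lemma}\label{lem:stir}
There is a smooth field $u:\R\times\R^d\to\R^d$, supported in time in a compact subset of $(0,1)$, with the following properties.
\begin{enumerate}
\item[(a)] It is divergence-free and $2\Z^d$-periodic, and $u_a(t,x)=0$ whenever $x_a\in\Z$.
\item[(b)] It extends to a smooth map on $\R\times\C^d$ that is holomorphic in the second variable.
\item[(c)] Let $T$ be its flow map from time $0$ to time $1$. If a unit cube of the integer grid is divided into cubes of side $1/\Lambda$, then any two of them, $q$ and $q'$, satisfy $|T(q)\cap q'|\geq\frac34|q||q'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard approximation of permutations by flows (cf.\ \cite{BG03}). Divide $[0,1]^d$ into small cubes of side $\Lambda^{-2}$. Each is specified by two vectors of base-$\Lambda$ digits. Consider the permutation that exchanges the two vectors. For all $q$ and $q'$, it sends one small cube of $q$ into $q'$, and that cube has volume $|q||q'|$. This permutation is a product of transpositions of adjacent small cubes.

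To realize one transposition, rescale the union of the two cubes to $[-1,1]\times[-\frac12,\frac12]^{d-1}$. Let $N\seteq(x_1^p+(2x_2)^p)^{1/p}$ for a large even integer $p$. The planar field $\nabla^\perp(N^2)$ is odd and homogeneous of degree one, and its orbits are the level curves of $N$. Hence the orbits have a common period, and half a period maps $(x_1,x_2)$ to $(-x_1,-x_2)$. Multiply this field by a smooth function of $(N,x_3,\ldots,x_d)$ that is compactly supported in $\{0<N<1,\ |x_3|,\ldots,|x_d|<\frac12\}$ and equals $1$ on most of that set. The product is smooth and divergence-free. Its flow exchanges the two cubes outside a set of arbitrarily small measure.

Running these flows one after another gives a smooth field, compactly supported in $(0,1)\times(0,1)^d$, that satisfies (c) in $[0,1]^d$ with $\frac78$ in place of $\frac34$. Extend it to $\R^d$ by reflection in the hyperplanes $\{x_a=j\}$, $j\in\Z$, and convolve in space with a Gaussian of small variance. The convolution gives (b). It also preserves the reflection symmetries, which give (a). As the variance tends to $0$, the fields converge in $C^1$ and the maps $T$ converge uniformly, so (c) holds for a small enough variance.
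\end{proof}

Let $\Omega_r\seteq\{z\in\C^d:|\mathrm{Im}\,z|<r\}$, and fix $K\geq1$ that bounds $|u|$, $|Du|$, and $|\partial_tu|$ on $\R\times\Omega_4$. The construction has one more parameter, an integer $J$ with
\begin{equation}\label{eq:J}
b^J\geq8K.
\end{equation}
It will be fixed in Section~\ref{sec:persist}.

\begin{definition}[Columns and pairs]
A \emph{column of level $k$} is a closed time interval $I$ of length $\tau_k$, together with a smooth divergence-free field $V$ on $I\times\T^d$, called its \emph{carrier}, and volume-preserving diffeomorphisms $\{\Phi_t:t\in I\}$ satisfying $\partial_t\Phi_t=V(t,\Phi_t)$, called its \emph{frame}. The \emph{tiles} of the column are the sets $\{(t,x):t\in I,\ x\in\Phi_t(Q)\}$ for $Q\in\cQ_k$.

Let $W$ be an interval of length $2\tau_k$, and let $V$ be such a field on $W$. Let $\Psi_t$ be the flow of $V$ that starts from the identity at time $\min W$. The \emph{pair} on $W$ with carrier $V$ consists of two columns of level $k$. They are the first half of $W$ with frame $\Psi_t$, and the second half with frame $x\mapsto\Psi_t\big(x+\frac{\ell_k}2(1,\ldots,1)\big)$.
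\end{definition}

For a diffeomorphism $\Phi$ and a field $w$, write $\Phi_*w\seteq(D\Phi\,w)\circ\Phi^{-1}$. If $\Phi$ preserves volume and $w$ is divergence-free, then so is $\Phi_*w$.

\begin{definition}[Subdivision]\label{def:sub}
Let $I$ be a column of level $k$ with carrier $V$ and frame $\Phi$. Cut $I$ into $M$ intervals of length $\tau_{k+1}$, then an interval $\Imid$ of length $2\tau_{k+1}$, and then $M$ more intervals of length $\tau_{k+1}$. The \emph{stirring field} of $I$ is $v_I\seteq(\Phi_t)_*u_I$, where
\[
u_I(t,x)\seteq\frac{\ell_k}{|\Imid|}\;u\!\left(\frac{t-\min\Imid}{|\Imid|},\frac x{\ell_k}\right).
\]
It vanishes for $t\notin\Imid$. The children of $I$ are of two kinds (see Figure~\ref{fig:tile}).
\begin{enumerate}
\item The $2M$ intervals of length $\tau_{k+1}$ are the \emph{outer children}. They are columns of level $k+1$, and they keep the carrier $V$ and the frame $\Phi$.
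\item The interval $\Imid$ is cut into $b^J$ equal parts. On each part we place the pair of level $k+1+J$ with carrier $V+v_I$. The resulting columns are the \emph{inner children}.
\end{enumerate}
\end{definition}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.75]
\draw[step=0.25,gray] (3,0) grid (5,4);
\draw[step=1] (0,0) grid (3,4);
\draw[step=1] (5,0) grid (8,4);
\draw[very thick] (0,0) rectangle (8,4);
\node at (1.5,-0.45) {outer};
\node at (4,-0.45) {$\Imid$};
\node at (6.5,-0.45) {outer};
\node at (-0.5,2) {$Q$};
\end{tikzpicture}
\caption{A schematic subdivision of one tile, with time running to the right. The fine tiles in the middle move with the stirring, which is not drawn.\label{fig:tile}}
\end{figure}

Start from the pairs of level $0$ with carrier $0$ on the intervals $[2j,2j+2]$, $j\in\Z$, and subdivide indefinitely. From now on, ``column'' and ``pair'' refer to those that arise in this way. We define
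\[
v\seteq\sum_Iv_I,
\]
where the sum runs over all columns. Distinct columns of the same level have disjoint interiors. During a column $I$, the field $v$ is the sum of the carrier of $I$ and the stirring fields of $I$ and its descendants.

\subsection{H\"older regularity}

\begin{lemma}\label{lem:holder}
Every column $I$ of level $k$ satisfies
\begin{equation}\label{eq:bounds}
|D\Phi_t^{\pm1}|\leq2,\qquad|v_I|\leq Kb\,\frac{\ell_k}{\tau_k},\qquad|Dv_I|\leq\frac{Kb}{\tau_k}.
\end{equation}
The series for $v$ converges uniformly to a divergence-free field in $C^\alpha(\R\times\T^d)$ of period $2$ in time.
\end{lemma}

\begin{proof}
We claim that the carrier of a pair of level $j$ extends holomorphically in space to $\Omega_{8\ell_j}$, and that
\begin{equation}\label{eq:carrier}
|DV|\leq\frac1{4\tau_j}\quad\text{on }\Omega_{8\ell_j}.
\end{equation}
This is trivial for the initial pairs. Assume it for some pair. Since $V$ is real on $\R^d$, we have $|\mathrm{Im}\,V(t,z)|\leq|\mathrm{Im}\,z|/(4\tau_j)$. The pair lasts for time $2\tau_j$, and $e^{1/2}<2$. Gronwall's inequality therefore shows that $\Psi_t$ and $\Psi_t^{-1}$ extend holomorphically to $\Omega_{4\ell_j}$, where
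\[
|\mathrm{Im}\,\Psi_t^{\pm1}(z)|\leq2|\mathrm{Im}\,z|,\qquad|D\Psi_t^{\pm1}|\leq2 .
\]
Both frames of the pair inherit these bounds.

Now let $I$ be a column of level $k\geq j$ obtained from this pair by passing to outer children zero or more times. It has one of these two frames. The map $\Phi_t^{-1}$ sends $\Omega_{2\ell_k}$ into $\Omega_{4\ell_k}$, where $|u_I|\leq Kb\ell_k/(2\tau_k)$. So $v_I$ is holomorphic on $\Omega_{2\ell_k}$ and bounded there by $Kb\ell_k/\tau_k$. Cauchy's estimate gives $|Dv_I|\leq Kb/\tau_k$ on $\Omega_{\ell_k}$. This proves \eqref{eq:bounds} for $I$. On $\Omega_{\ell_k}\supseteq\Omega_{8\ell_{k+1+J}}$, we get from \eqref{eq:J} that
\[
|D(V+v_I)|\leq\frac{2Kb}{\tau_k}\leq\frac1{4\tau_{k+1+J}}.
\]
Thus \eqref{eq:carrier} holds for the pairs in $\Imid$, and the induction is complete.

By \eqref{eq:speeds} and \eqref{eq:bounds}, the series converges uniformly and all carriers satisfy $|V|\lesssim1$. Differentiating the definition of $v_I$ gives
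\[
\partial_tv_I=(\Phi_t)_*\partial_tu_I-V\cdot\nabla v_I+v_I\cdot\nabla V,
\]
so $|\partial_tv_I|\lesssim1/\tau_k$. Hence the sum of the stirring fields of level $k$ has size $\lesssim\ell_k^\alpha$, and its space-time Lipschitz constant is $\lesssim\ell_k^{\alpha-1}$. The H\"older bound follows from $\sum_k\min(\ell_k^\alpha,\ell_k^{\alpha-1}h)\lesssim h^\alpha$.
\end{proof}

\subsection{Persistence of tiles}\label{sec:persist}

Define the P\'eclet numbers $\Pe_k\seteq\ell_k^2/(\kappa\tau_k)$. They tend to $0$ as $k\to\infty$, and
\begin{equation}\label{eq:pe}
1\leq\Pe_k/\Pe_{k+1}\leq\Lambda^2 .
\end{equation}
We will show that when $\Pe_k$ is large, little of the scalar escapes from a tile of level $k$. Say that $A$ is \emph{carried to $B$ over $[s,t]$ with error $\e$} if $|A|=|B|$ and $\|P_{s,t}\1_A-\1_B\|\leq\e|A|^{1/2}$. Errors add over consecutive intervals, because $P_{s,t}$ is a contraction.

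\begin{observation}\label{obs:overlap}
Suppose that $A$ is carried to $A'$ over $[s,r]$ with error $\e_1$, that $B'$ is carried to $B$ over $[r,t]$ with error $\e_2$, and that $|A|=|B|$. Then
\[
\langle P_{s,t}\1_A,\1_B\rangle\geq|A'\cap B'|-\big(\e_1+\sqrt{2\e_2}\big)|A| .
\]
Indeed, $\|P_{r,t}^*\1_B-\1_{B'}\|^2\leq2|B|-2\langle\1_B,P_{r,t}\1_{B'}\rangle\leq2\e_2|B|$, and the left side above equals $\langle P_{s,r}\1_A,P^*_{r,t}\1_B\rangle$.
\end{observation}

For a column $I$, let $U_t$ be the flow of $u_I$ that starts from the identity at time $\min\Imid$, and let $T_I\seteq U_{\max\Imid}$.

\begin{lemma}\label{lem:persist}
For every $\e>0$, there are an integer $J$ satisfying \eqref{eq:J} and a number $\Pe_*$ such that the following hold for every $\kappa$ and every column $I$. Let $k$ be the level of $I$, and let $\Phi$ be its frame.
\begin{enumerate}
\item[(a)] If $\Pe_k\geq\Pe_*$, then for all $Q\in\cQ_k$ and $[s,t]\subseteq I$, the set $\Phi_s(Q)$ is carried to $\Phi_t(Q)$ over $[s,t]$ with error $\e$.
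\item[(b)] If $\Pe_{k+1}\geq\Pe_*$ and $\Imid=[s,t]$, then for all $q\in\cQ_{k+1}$, the set $\Phi_s(q)$ is carried to $\Phi_t(T_I(q))$ over $[s,t]$ with error $\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
A descendant of $I$ of level at most $k+J$ is reached through outer children only, so it has the frame $\Phi$. During $I$ we may therefore write
\[
v=V+(\Phi_t)_*\bar u+w .
\]
Here $V$ is the carrier of $I$, the field $\bar u$ is the sum of $u_{I'}$ over $I$ and those descendants, and $w$ collects the descendants of level greater than $k+J$. By \eqref{eq:speeds} and \eqref{eq:bounds},
\[
|w|\leq\eta_J\frac{\ell_k}{\tau_k},\qquad\eta_J\seteq2Kb\sum_{i>J}b^{-i\alpha/(1-\alpha)},
\]
and $\eta_J\to0$ as $J\to\infty$. At each time, at most one term of $\bar u$ is nonzero. Hence $|D\bar u|\leq Kb^{J+1}/\tau_k$. We also have $\bar u_a=0$ on $\{x_a\in\ell_k\Z\}$, and $\bar u=u_I$ during $\Imid$.

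Fix $\mu\in(0,\frac12)$. For a cube $Q$ of side $\ell$, define $\chi_Q(x)\seteq\min\{1,\dist(x,Q^c)/(\mu\ell)\}$. This function differs from $\1_Q$ only on a collar of measure at most $2d\mu|Q|$. At almost every point of the collar, its gradient has length $1/(\mu\ell)$ and is normal to a face of $Q$ at distance at most $\mu\ell$.

For (a), apply Lemma~\ref{lem:compare} to $\phi_r\seteq\chi_Q\circ\Phi_r^{-1}$. The maximum principle gives $|e|\leq1$, and
\[
\partial_r\phi+v\cdot\nabla\phi=(\bar u\cdot\nabla\chi_Q)\circ\Phi_r^{-1}+w\cdot\nabla\phi .
\]
The normal component of $\bar u$ vanishes on the faces of $Q$, so $|\bar u\cdot\nabla\chi_Q|\leq Kb^{J+1}/\tau_k$ on the collar. By \eqref{eq:bounds}, we have $\int|\nabla\phi_r|\leq C_d|Q|/\ell_k$ and $\|\nabla\phi_r\|^2\leq C_d|Q|/(\mu\ell_k^2)$. Integrating over a time of at most $\tau_k$ yields
\begin{equation}\label{eq:err-a}
\|e_t\|^2\leq C_d\left(Kb^{J+1}\mu+\eta_J+\frac1{\mu\,\Pe_k}\right)|Q| .
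\end{equation}

For (b), take $\phi_r\seteq\chi_q\circ(\Phi_r\circ U_r)^{-1}$. The maps $\Phi_r\circ U_r$ move with velocity $V+v_I$, so $\partial_r\phi+v\cdot\nabla\phi=w\cdot\nabla\phi$. They preserve volume, and their inverses are $2\exp(K)$-Lipschitz. The same computation gives
\begin{equation}\label{eq:err-b}
\|e_t\|^2\leq C_d\exp(2K)\left(\Lambda\eta_J+\frac1{\mu\,\Pe_{k+1}}\right)|q| .
\end{equation}

In both cases, replacing the cutoff by the indicator at times $s$ and $t$ adds at most $2\sqrt{2d\mu}$ to the error. Recall that $K$ and $\Lambda$ do not depend on $J$. So we can make the total error at most $\e$ by choosing first $J$ large, then $\mu$ small, and finally $\Pe_*$ large.
\end{proof}

We now fix $\e>0$ with
\begin{equation}\label{eq:eps}
(M+1)\e+\sqrt{2M\e}\leq\tfrac14\Lambda^{-d},
\end{equation}
and take $J$ and $\Pe_*$ from Lemma~\ref{lem:persist}. This completes the definition of $v$. All of the parameters depend only on $d$ and $\alpha$.

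\subsection{Effective resistances}

In an electrical network, the effective resistance is the largest possible ratio of a squared potential drop to the energy dissipated. We make the analogous definition for tiles. Given a column $I$ of level $k$ and a solution $\theta$ on $I$, define the variance within tiles at time $t\in I$ by
\[
\Var_I(t)\seteq\sum_{Q\in\cQ_k}\ \min_{c\in\R}\int_{\Phi_t(Q)}(\theta_t-c)^2\,dx .
\]
This is continuous in $t$. Let $\rho_k$ be the least number such that
\[
\min_{t\in I}\Var_I(t)\leq\rho_k\,\cE(I)
\]
for every column $I$ of level $k$ and every solution on $I$. Note that $\rho_k$ depends on $\kappa$.

\begin{theorem}\label{thm:resistance}
It holds that $\rho_k\lesssim1$ for all $k\geq0$ and $\kappa\in(0,1]$.
\end{theorem}

At small scales, molecular diffusion is enough. The Poincar\'e inequality on cubes and \eqref{eq:bounds} give $\Var_I(t)\leq C_d\ell_k^2\|\nabla\theta_t\|^2$. Averaging over $t\in I$, we find that
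\begin{equation}\label{eq:base}
\rho_k\leq C_d\,\Pe_k .
\end{equation}
The larger scales are handled by the following recursion.

\begin{lemma}\label{lem:recursion}
If $\Pe_{k+1}\geq\Pe_*$, then $\rho_k\leq\frac12\rho_{k+1}+6$.
\end{lemma}

\begin{proof}
Let $I$ be a column of level $k$ with frame $\Phi$. Among the $M$ outer children that precede $\Imid$, let $I'$ be one with the least dissipation. Choose $I''$ in the same way among the $M$ that follow $\Imid$. Then $\cE(I')+\cE(I'')\leq\cE(I)/M$. So there are times $s\in I'$ and $t\in I''$ with
\begin{equation}\label{eq:parallel}
\Var_{I'}(s)+\Var_{I''}(t)\leq\frac{\rho_{k+1}}M\,\cE(I).
\end{equation}

For $q,q'\in\cQ_{k+1}$, let $c_q$ be the mean of $\theta_s$ on $\Phi_s(q)$, and let $c'_{q'}$ be the mean of $\theta_t$ on $\Phi_t(q')$. Put $\pi(q,q')\seteq\langle P_{s,t}\1_{\Phi_s(q)},\1_{\Phi_t(q')}\rangle$. Lemma~\ref{lem:graph} gives
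\begin{equation}\label{eq:energy}
\sum_{q,q'}\pi(q,q')(c_q-c'_{q'})^2\leq3\big(\cE(I)+\Var_{I'}(s)+\Var_{I''}(t)\big).
\end{equation}

Next we bound the weights from below. Let $r\seteq\max\Imid$. All of the outer children have the frame $\Phi$, so we can apply Lemma~\ref{lem:persist}(a) to each of them in turn, and Lemma~\ref{lem:persist}(b) to $I$. We find that $\Phi_s(q)$ is carried to $\Phi_r(T_I(q))$ over $[s,r]$ with error $(M+1)\e$. Likewise, $\Phi_r(q')$ is carried to $\Phi_t(q')$ over $[r,t]$ with error $M\e$.

Suppose that $q$ and $q'$ lie in the same cube $Q\in\cQ_k$. Each of them is a union of grid cubes of side $\ell_k/\Lambda$. Summing Lemma~\ref{lem:stir}(c) over these cubes gives $|T_I(q)\cap q'|\geq\frac34|q||q'|/|Q|$. Since $|q'|/|Q|\geq\Lambda^{-d}$, Observation~\ref{obs:overlap} and \eqref{eq:eps} show that
\[
\pi(q,q')\geq\frac{|q||q'|}{2|Q|}.
\]

Let $c_Q$ be the mean of $\theta_s$ on $\Phi_s(Q)$. It minimizes $c\mapsto\sum_{q\subseteq Q}|q|(c_q-c)^2$, and therefore
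\[
\sum_{q\subseteq Q}|q|(c_q-c_Q)^2\leq\sum_{q'\subseteq Q}\frac{|q'|}{|Q|}\sum_{q\subseteq Q}|q|(c_q-c'_{q'})^2\leq2\sum_{q,q'\subseteq Q}\pi(q,q')(c_q-c'_{q'})^2 .
\]
Summed over $Q$, the left side equals $\Var_I(s)-\Var_{I'}(s)$. Using \eqref{eq:energy} and then \eqref{eq:parallel}, we conclude that
\[
\Var_I(s)\leq6\,\cE(I)+7\big(\Var_{I'}(s)+\Var_{I''}(t)\big)\leq\left(6+\frac7M\rho_{k+1}\right)\cE(I).
\]
Since $M=14$, this is the desired bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resistance}]
Let $R\seteq\max(12,C_d\Lambda^2\Pe_*)$, with $C_d$ as in \eqref{eq:base}. If $\Pe_{k+1}<\Pe_*$, then $\rho_k\leq R$ by \eqref{eq:pe} and \eqref{eq:base}. This covers all sufficiently large $k$. For every other $k$, Lemma~\ref{lem:recursion} shows that $\rho_{k+1}\leq R$ implies $\rho_k\leq R$. The theorem follows by downward induction.
\end{proof}

\section{Structure functions and dispersion}

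\subsection{From tiles to increments}

Theorem~\ref{thm:resistance} says nothing about jumps across the walls of tiles. The shift between the two columns of a pair is there to control them.

\begin{lemma}\label{lem:pair}
Let $W$ be the time interval of a pair of level $k$, and let $\theta$ be a solution on $W$. Then $S(\theta_s,\ell_k)\lesssim\cE(W)$ for some $s\in W$.
\end{lemma}

\begin{proof}
Suppose first that $\Pe_k<\Pe_*$. Choose $s\in W$ with $\|\nabla\theta_s\|^2\leq\cE(W)/(4\kappa\tau_k)$. Then $S(\theta_s,\ell_k)\lesssim\Pe_k\,\cE(W)\lesssim\cE(W)$.

Now assume that $\Pe_k\geq\Pe_*$. Let $I$ and $I'$ be the two columns of the pair, and let $\Psi$ be the flow of its carrier. Let $\cQ'_k$ be the translate of $\cQ_k$ by $\frac{\ell_k}2(1,\ldots,1)$. By Theorem~\ref{thm:resistance}, there are times $s\in I$ and $t\in I'$ with $\Var_I(s)+\Var_{I'}(t)\lesssim\cE(W)$. Let $c_Q$ be the mean of $\theta_s$ on $\Psi_s(Q)$ for $Q\in\cQ_k$, and let $c'_{Q'}$ be the mean of $\theta_t$ on $\Psi_t(Q')$ for $Q'\in\cQ'_k$.

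Write $Q\sim Q'$ if $|Q\cap Q'|>0$, in which case $|Q\cap Q'|\geq2^{-d}|Q|$. Apply Lemma~\ref{lem:persist}(a) to both columns, and Observation~\ref{obs:overlap} at the midpoint of $W$. With \eqref{eq:eps}, this gives
\[
\langle P_{s,t}\1_{\Psi_s(Q)},\1_{\Psi_t(Q')}\rangle\geq2^{-d-1}|Q|\qquad\text{whenever }Q\sim Q'.
\]
Hence Lemma~\ref{lem:graph} yields $\sum_{Q\sim Q'}|Q|(c_Q-c'_{Q'})^2\lesssim\cE(W)$.

Let $F\seteq\sum_Qc_Q\1_Q$. If $|h|\leq\ell_k$, then for almost every $x$ the cubes of $\cQ_k$ containing $x$ and $x+h$ share a vertex. Both of them overlap the cube of $\cQ'_k$ centered at that vertex. Comparing their values through this cube, we get $S(F,\ell_k)\lesssim\cE(W)$. Finally, $\Psi_s$ preserves volume and is $2$-bi-Lipschitz, so
\[
\omega(\theta_s,\ell_k)\leq\Var_I(s)^{1/2}+\omega(F\circ\Psi_s^{-1},\ell_k)\leq\Var_I(s)^{1/2}+C_d\,\omega(F,\ell_k).
\]
An application of \eqref{eq:equiv} finishes the proof.
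\end{proof}

Pairs occur near every time and at every scale. This is the only place where we need the middle intervals to be filled.

\begin{lemma}\label{lem:ubiquity}
Every time interval of length $\tau\leq1$ contains a pair whose level $k$ satisfies $\tau_k\asymp\tau$.
\end{lemma}

\begin{proof}
Follow a chain of columns that contain the midpoint of the interval, starting from level $0$ and passing to a child at each step. Each step reduces the length by a factor of at most $b^{J+1}$. Let $I$ be the first column in the chain with $|I|\leq\tau/2$. Then $I$ lies in the given interval, and $|I|>b^{-J-1}\tau/2$. Any pair of inner children of $I$ has $\tau_k=b^{-J-1}|I|$.
\end{proof}

\subsection{The local law}

The next lemma says that a H\"older flow cannot move variance between scales faster than the turnover time allows. It is a variant of the commutator argument of \cite{CET94}, and it uses only the spatial H\"older norm of the velocity.

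\begin{lemma}\label{lem:speed}
Suppose that $0\leq t-s\leq\ell^{1-\alpha}$ and $\kappa(t-s)\leq\ell^2$. Then every solution on $[s,t]$ satisfies
\[
S(\theta_t,\ell)+\cE[s,t]\lesssim S(\theta_s,\ell).
\]
\end{lemma}

\begin{proof}
Put $\tau\seteq\ell^{1-\alpha}$. Let $v_\ell$ be a spatial mollification of $v$ at scale $\ell$. It is divergence-free, with $|v-v_\ell|\lesssim\ell/\tau$ and $|Dv_\ell|\lesssim1/\tau$. Given a smooth $g$, let $\phi$ solve $\partial_r\phi+v_\ell\cdot\nabla\phi=0$ with $\phi_s=g$. For $r\in[s,t]$, we have
\[
\|\nabla\phi_r\|\lesssim\|\nabla g\|,\qquad\|\partial_r\phi+v\cdot\nabla\phi\|\lesssim\frac\ell\tau\|\nabla g\| .
\]
With $e_r=P_{s,r}g-\phi_r$, Lemma~\ref{lem:compare} gives
\[
\frac d{dr}\|e_r\|^2+\kappa\|\nabla e_r\|^2\leq\frac{\|e_r\|^2}\tau+C\left(\kappa+\frac{\ell^2}\tau\right)\|\nabla g\|^2
\]
for some $C\lesssim1$. By Gronwall's inequality,
\[
\|e_t\|^2+\kappa\int_s^t\|\nabla e_r\|^2\,dr\lesssim\ell^2\|\nabla g\|^2 .
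\]

Now decompose $\theta_r=P_{s,r}(\theta_s-g)+e_r+\phi_r$. The first term has norm at most $\|\theta_s-g\|$, and it dissipates at most $\|\theta_s-g\|^2$. It follows that
\[
\omega(\theta_t,\ell)+\cE[s,t]^{1/2}\lesssim\|\theta_s-g\|+\ell\|\nabla g\| .
\]
Take the infimum over $g$ and use \eqref{eq:equiv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The assumption $\ell\geq\ell_\kappa$ says that $\kappa\tau\leq\ell^2$, so the first inequality follows from Lemma~\ref{lem:speed}. For the second, Lemma~\ref{lem:ubiquity} provides a pair on some $W\subseteq[t-\tau,t]$ whose level $k$ has $\ell_k\asymp\ell$. Take $s\in W$ as in Lemma~\ref{lem:pair}. Using Lemma~\ref{lem:speed} once more,
\[
S(\theta_t,\ell)\lesssim S(\theta_s,\ell)\asymp S(\theta_s,\ell_k)\lesssim\cE(W)\leq\cE[t-\tau,t].\qedhere
\]
\end{proof}

\begin{remark}[No atoms in time]
Apply Theorem~\ref{thm:local} at time $t-r$ with $\tau=2r$, where $\ell_\kappa^{1-\alpha}\leq2r\leq1$. It gives $\cE[t-r,t+r]\leq C\,\cE[t-3r,t-r]$, and hence
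\[
\cE[t-r,t+r]\leq\frac C{C+1}\,\cE[t-3r,t+3r].
\]
By iteration, every limit of $\|\theta_t\|^2$ along a sequence $\kappa\to0$, with a fixed datum, is locally H\"older continuous after the initial time.
\end{remark}

\subsection{The Obukhov--Corrsin law}

\begin{proof}[Proof of Theorem~\ref{thm:oc}]
The regularity of $v$ was shown in Lemma~\ref{lem:holder}. Put $\tau\seteq\ell^{1-\alpha}$. If $\ell<\ell_\kappa$, then
\[
\int_s^\infty S(\theta_t,\ell)\,dt\lesssim\ell^2\int_s^\infty\|\nabla\theta_t\|^2\,dt\leq\frac{\ell^2}\kappa\|f\|^2\leq\tau\|f\|^2 .
\]
Suppose then that $\ell\geq\ell_\kappa$. Since $f$ has mean zero and $\kappa>0$, we have $\|\theta_t\|\to0$ as $t\to\infty$. Therefore
\begin{equation}\label{eq:telescope}
\int_s^\infty\cE[t,t+\tau]\,dt=\int_s^{s+\tau}\|\theta_t\|^2\,dt\in\left[\tau\|\theta_{s+\tau}\|^2,\ \tau\|f\|^2\right].
\end{equation}
For $t\leq s+\tau$, use the trivial bound $S(\theta_t,\ell)\leq4\|f\|^2$. For $t>s+\tau$, use Theorem~\ref{thm:local}. Together with \eqref{eq:telescope}, these give \eqref{eq:oc-upper}.

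For \eqref{eq:oc-lower}, Lemma~\ref{lem:speed} gives $S(\theta_t,\ell)\gtrsim\cE[t,t+\tau]$ for all $t\geq s$. It also gives $\cE[s,s+\tau]\lesssim\ell^2\|\nabla f\|^2$. If the constant in $L_f$ is small enough, then $L_f\leq1$, and $\ell\leq L_f$ implies $\|\theta_{s+\tau}\|^2\geq\frac12\|f\|^2$. Now \eqref{eq:telescope} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
Normalize so that $\|f\|=1$. We have $\Theta_t=\int_{-\infty}^tP_{s,t}f\,dB_s$. The It\^o isometry and the periodicity of $v$ give
\[
E(\xi)=\frac12\int_0^2\int_s^\infty\big|\widehat{P_{s,t}f}(\xi)\big|^2\,dt\,ds .
\]
Define $\Sigma(\ell)\seteq\sum_\xi\min(1,\ell|\xi|)^2E(\xi)$. By \eqref{eq:equiv} and Theorem~\ref{thm:oc}, we have $\Sigma(\ell)\lesssim\ell^{1-\alpha}$ for $\ell\leq1$, and the reverse inequality holds for $\ell\in[\ell_\kappa,L_f]$. The sum in the corollary is at most $\Sigma(1/N)$, which proves the upper bound.

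For the lower bound, take $\ell\seteq1/(\sqrt\lambda N)$, which lies in $[\ell_\kappa,L_f]$. Then $\Sigma(\ell)\gtrsim\lambda^{-(1-\alpha)/2}N^{\alpha-1}$. The modes with $|\xi|<N$ contribute at most $\lambda^{-1}\Sigma(1/N)\lesssim\lambda^{-1}N^{\alpha-1}$ to $\Sigma(\ell)$. Those with $|\xi|\geq\lambda N$ contribute at most $\Sigma(1/(\lambda N))\lesssim\lambda^{-(1-\alpha)}N^{\alpha-1}$. In these estimates the implicit constants do not depend on $\lambda$. For $\lambda$ large enough, the modes with $N\leq|\xi|<\lambda N$ must therefore supply at least half of $\Sigma(\ell)$.
\end{proof}

\subsection{Anomalous dissipation and pair dispersion}

\begin{proof}[Proof of Theorem~\ref{thm:richardson}]
Put $t\seteq s+r$ and $\ell\seteq r^{1/(1-\alpha)}$, and let $\theta$ have mean zero. If $\kappa r\leq\ell^2$, then $\ell\geq\ell_\kappa$, and the second inequality of Theorem~\ref{thm:local} gives
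\[
\cE[s,t]\gtrsim S(\theta_t,\ell)\gtrsim\ell^2\|\theta_t\|^2 .
\]
If $\kappa r>\ell^2$, then the Poincar\'e inequality on $\T^d$ gives $\cE[s,t]\gtrsim\kappa r\|\theta_t\|^2$. In both cases $\cE[s,t]\gtrsim\sigma\|\theta_t\|^2$. Since $\|\theta_s\|^2=\|\theta_t\|^2+\cE[s,t]$ and $\sigma\leq2$, the first claim follows.

As $v$ is divergence-free, \eqref{eq:ad} is the forward equation of $X$. Thus $\E[g(X_t)\mid X_s=x]=P^*_{s,t}g(x)$, and
\begin{equation}\label{eq:two-point}
\E\big[(g(X_t)-g(X'_t))^2\big]=2\big(\|g\|^2-\|P_{s,t}^*g\|^2\big).
\end{equation}
Let $g$ range over the functions $\cos2\pi x_a$ and $\sin2\pi x_a$ for $1\leq a\leq d$. The sum of $(g(x)-g(y))^2$ over these functions is comparable to $\dist(x,y)^2$. So it suffices to show that \eqref{eq:two-point} has order $\sigma$ for each of them.

The lower bound follows from the first claim, because $P_{s,t}$ and its adjoint have the same norm on mean-zero functions. For the upper bound, note that $P^*_{s,t}$ is the solution operator for the field $-v(s+t-\cdot,\cdot)$, which has the same H\"older norm as $v$. Lemma~\ref{lem:speed} applies to this field at scale $\sqrt\sigma$, and it gives
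\[
\|g\|^2-\|P^*_{s,t}g\|^2\lesssim S(g,\sqrt\sigma)\lesssim\sigma .\qedhere
\]
\end{proof}

\end{document}
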